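\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Eco}{\mathbb{E}^{\mathrm{co}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\sD}{\mathsf{D}}
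\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\Disk}{\mathsf{Disk}}
\DeclareMathOperator*{\colim}{\mathsf{colim}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\hAut}{hAut}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Little discs operads of aspherical manifolds]{Little discs operads of aspherical manifolds and Poincar\'e duality groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a Poincar\'e duality group $\Gamma$ of dimension $n\geq 3$ with a finite classifying space we attach an $\infty$-operad, built from discrete operads of well-separated finite subsets of $\Gamma$. Its space of colours is $B\Gamma$. The operations at each colour form an operad which has the homology of the little $n$-discs operad and is a quasi-isometry invariant of $\Gamma$.

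\noindent When $\Gamma$ is the fundamental group of a closed aspherical manifold $M$, we prove that this $\infty$-operad is Lurie's $\E_M$. Hence $\E_M$, and with it the $\infty$-category of locally constant factorization algebras on $M$, is a functor of the homotopy type of $M$. This is the analogue for little discs of the conjecture that homotopy equivalences of closed aspherical manifolds are tangential, and it needs no hypothesis on the group.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction and main results}

\subsection*{Introduction}
Inverting the unary operations of a discrete operad can produce a great deal of topology. The basic example comes from a topological $n$-manifold $M$. Its open discs are the colours of a discrete operad $\Disk(M)$, whose operations are the inclusions of disjoint discs in a larger one. Lurie proved that the localization of $\Disk(M)$ is an $\infty$-operad $\E_M$, a twisted form of the little discs operad $\E_n$ \cite[\S 5.4.5]{HA}. Its algebras are the locally constant factorization algebras on $M$.

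This example motivates the work of Pratali \cite{Pr}, who models algebras over a $\Sigma$-free discrete operad by dendroidal left fibrations. It also raises two questions. How much of the manifold survives in $\E_M$? Can $\E_M$ be obtained from discrete data in which no discs appear?

These are questions about the tangent bundle. Indeed, $\E_M$ amounts to the homotopy type of $M$ together with the composite
\[
\theta_M\colon M\longrightarrow B\Top(n)\longrightarrow B\Aut(\E_n),
\]
where the first map classifies the tangent microbundle \cite{KK2}. The second map is not an equivalence for $n\geq 3$ \cite{KK1}, and much about its target is unknown \cite[\S 4]{Ku}.

For closed \emph{aspherical} manifolds they meet three classical problems, surveyed in \cite{Lue}. Borel asked whether every homotopy equivalence $f\colon M\to N$ of such manifolds is homotopic to a homeomorphism. A weaker conjecture says that $f$ is tangential, and it implies the Novikov conjecture for $f$. Ferry and Weinberger proved tangentiality for a nonpositively curved target \cite{FW}. Finally, Wall asked whether Poincar\'e duality groups are fundamental groups of closed aspherical manifolds. Negative answers to the questions of Borel and Wall in dimension four have recently been announced \cite{OA1,OA2}.

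In this work we show that the tangentiality conjecture holds for all groups once $\Top(n)$ is replaced by $\Aut(\E_n)$. We do so by constructing $\E_M$ from the fundamental group alone, in a way that makes sense even when there is no manifold.

\subsection*{Main results}
Let $\Gamma$ be a finitely generated group with a word metric, and let $\sigma\colon[0,\infty)\to[0,\infty)$ be an increasing function. Call two non-empty finite subsets of $\Gamma$ \emph{$\sigma$-separated} if their distance exceeds the value of $\sigma$ on the larger of their diameters. These subsets are the colours of a discrete $\Sigma$-free operad $\sS_\sigma(\Gamma)$. It has an operation $(U_1,\dots,U_k)\to U$ whenever the $U_i$ are pairwise $\sigma$-separated and contained in $U$.

We take the dendroidal Rezk nerves of these operads, let $\sigma$ grow, and complete the resulting pro-spaces with respect to integral cohomology. This gives a dendroidal space $\cC(\Gamma)$ on which $\Gamma$ acts. For an aspherical space $K$ with fundamental group $\Gamma$, the homotopy orbits
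\[
\Eco_K\simeq \cC(\Gamma)_{h\Gamma}
\]
are functorial in homotopy equivalences of $K$. We call $\Eco_K$ the \emph{coarse little discs operad} of $K$.

\begin{theorem*}[Theorem \ref{main}]
For every closed aspherical topological manifold $M$ of dimension $n\geq 3$, there is an equivalence of $\infty$-operads $\E_M\simeq \Eco_M$. It induces the identity of $M$ on spaces of colours and is equivariant for the discrete group of homeomorphisms of $M$.
\end{theorem*}

\begin{corollary*}[Corollaries \ref{invariance} and \ref{action}]
Every homotopy equivalence $f\colon M\to N$ of closed aspherical manifolds lifts to an equivalence $\E_M\simeq\E_N$. In particular $\theta_N\circ f\simeq\theta_M$, and $M$ and $N$ have equivalent $\infty$-categories of locally constant factorization algebras, in any symmetric monoidal $\infty$-category. In dimension at least three, the $\infty$-group $\hAut(M)$ of homotopy automorphisms acts on $\E_M$, extending the action of the homeomorphisms.
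\end{corollary*}

To our knowledge, such a lift was previously available only when $f$ was known to be tangential. Our second result is the corresponding existence statement.

\begin{theorem*}[Theorem \ref{duality}]
Let $K$ be a finite aspherical complex whose fundamental group $\Gamma$ is a Poincar\'e duality group of dimension $n\geq 3$. Then $\Eco_K$ is an $\infty$-operad with space of colours $K$. Its operations at any colour form the reduced $\infty$-operad $\cC(\Gamma)$, which is a quasi-isometry invariant of $\Gamma$. The spaces of operations of $\cC(\Gamma)$ are simply connected, and their cohomology rings, with the operadic structure maps, are those of $\E_n$.
\end{theorem*}

The closest earlier result is due to Calaque and Carmona \cite{CC}: the operad of Euclidean discs of radius greater than a fixed constant localizes to $\E_n$. Their proof uses the dilations of $\mathbb{R}^n$. Arakawa, Carmona and Pratali \cite{ACP} prove further results of this kind, for instance for cones in a lattice, and we use their description of localizations by Rezk nerves. The idea of reading the tangent bundle off the large-scale geometry of the universal cover comes from work on the Novikov conjecture, notably \cite{FW}. Our use of duality is in the spirit of the coarse Alexander duality of Kapovich and Kleiner \cite{KaKl}. The separation condition is a non-linear version of that of Callahan and Kosaraju \cite{CK}.

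\subsection*{Strategy}
The universal cover $X$ of $M$ has no dilations in general, and need not be simply connected at infinity \cite{Da}. So we cannot expect any single operad $\sS_\sigma(\Gamma)$ to have the correct localization. We work with all $\sigma$ at once and compute only cohomology.

The point is that one definition covers two regimes. If $\sigma(0)=0$, distinct points of $X$ are always $\sigma$-separated, and the operad receives the small discs of $X$. If $\sigma(0)$ is large, it only sees the coarse geometry of $X$, which is that of $\Gamma$.

For a tree $T$, we replace the Rezk nerve at $T$ by an open subset of a power of $X$, consisting of the configurations which cluster according to $T$. Adding points one at a time, we find the same cohomology, with the same basis, in both regimes (Proposition \ref{basis}). Configuration spaces of $\mathbb{R}^n$ are simply connected for $n\geq 3$, so this is enough to recover $\E_M$.

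\subsection*{Outline}
\begin{enumerate}
\item In Section \ref{s1} we recall Rezk nerves and set up the completion of pro-spaces.
\item In Section \ref{s2} we construct $\cC(\Gamma)$ and $\Eco_K$, and prove coarse invariance.
\item In Section \ref{s3} we compute the cohomology of the spaces of clustered configurations.
\item In Section \ref{s4} we deduce the theorem on Poincar\'e duality groups.
\item In Section \ref{s5} we prove the comparison with $\E_M$ and its corollaries. We end by saying what these results leave open.
\end{enumerate}

\section{Recollections: Rezk nerves and completion}\label{s1}

\subsection{Notation and convention}
Manifolds are topological and connected, and a \emph{disc} in an $n$-manifold is an open subset homeomorphic to $\mathbb{R}^n$. Cohomology is integral unless coefficients are shown. Colimits of spaces are homotopy colimits. We write $\Conf_k(X)$ for the ordered configuration space, and $B(x,r)$ and $\overline B(x,r)$ for open and closed balls.

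For trees we follow \cite[\S 1]{Pr}. The tree with one edge is $\eta$, the $k$-corolla is $C_k$, and $C_v\subseteq T$ is the corolla of a vertex $v$. The set of edges is $E(T)$, and $e\leq f$ means that $f$ lies on the path from $e$ to the root. Two distinct inputs of the same vertex are called \emph{siblings}. We identify $\infty$-operads with complete dendroidal Segal spaces \cite{HM}.

\subsection{Operads of subsets}
\begin{deff}
Consider a family of non-empty subsets of a set, with a symmetric relation $\perp$ which implies disjointness and is inherited by smaller members of the family. The associated \emph{operad of subsets} $P$ has these subsets as colours. The set $P(U_1,\dots,U_k;U)$ is a point if $U_i\subseteq U$ for all $i$ and $U_i\perp U_j$ for all $i\neq j$, and is empty otherwise.
\end{deff}

The inputs of an operation are distinct, so $P$ is $\Sigma$-free. The discs in a manifold $M$, with the relation of disjointness, give $\Disk(M)$.

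A map $F\colon T\to P$ from a tree is a family of colours $F(e)$, with $F(e)\subseteq F(f)$ for $e\leq f$ and $F(e)\perp F(f)$ for siblings. These maps form a poset $P^T$ under inclusion. The \emph{Rezk nerve} of $P$ is the dendroidal space of their classifying spaces,
\[
\cR(P)_T=|P^T|.
\]
If two maps $\varphi,\psi\colon P\to P'$ satisfy $\varphi(U)\subseteq\psi(U)$ for all $U$, they induce homotopic maps $\cR(P)_T\to\cR(P')_T$.

We rely on the following three results.

\begin{theorem}\label{cited}\hfill
\begin{enumerate}
\item \cite[Theorem A]{ACP} If $\cR(P)$ is a complete dendroidal Segal space, then it is the localization of $P$ at all unary operations.
\item \cite[Theorem 5.4.5.9]{HA} The localization of $\Disk(M)$ at all unary operations is $\E_M$.
\item \cite[Theorem A.3.1]{HA} Let $\chi$ be a monotone map from a poset $A$ to the open subsets of a topological space $Z$. If $\{a\in A: z\in\chi(a)\}$ is weakly contractible for all $z\in Z$, then $\colim_A\chi\to Z$ is an equivalence.
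\end{enumerate}
\end{theorem}

A dendroidal space $Z$ is a \emph{reduced $\infty$-operad} if $Z_{C_0}$ and $Z_{C_1}$ are contractible and $Z_T\to\prod_v Z_{C_v}$ is an equivalence for all $T$. In particular $Z_\eta$ is then contractible.

\begin{lemma}\label{assembly}
Let $Z$ be a functor from a space $K$ to reduced $\infty$-operads. Its colimit, formed tree by tree, is an $\infty$-operad with space of colours $K$.
\end{lemma}

\begin{proof}
At a tree $T$ the colimit maps to $K$ with fibres $Z(b)_T$. The Segal maps are therefore maps over $K$ which are equivalences on fibres. On linear trees the colimit is constant with value $K$, so it is complete.
\end{proof}

\subsection{Completion of pro-spaces}
For a pro-space $Y=\{Y_i\}$, put $H^*(Y;G)=\colim_i H^*(Y_i;G)$. A map of pro-spaces is a \emph{cohomology equivalence} if it induces an isomorphism for $G=\Z$, hence for all finitely generated abelian groups $G$.

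We use a variant of the completions of \cite{AM,BK}. Let $\cT$ be the $\infty$-category of simply connected spaces whose homotopy groups are finitely generated and almost all zero. The \emph{completion} $Y^\wedge$ is the space of natural transformations from the functor
\[
A\longmapsto \Map(Y,A)=\colim_i\Map(Y_i,A)
\]
on $\cT$ to the inclusion of $\cT$ in spaces. It is functorial in $Y$. Evaluation at $K(\Z,q)$ gives natural maps $H^q(Y)\to H^q(Y^\wedge)$ for $q\geq 2$, compatible with cup products.

\begin{lemma}\label{completion}\hfill
\begin{enumerate}
\item Completion takes cohomology equivalences to equivalences.
\item If $Z$ is a simply connected space of finite type, then $Z\simeq Z^\wedge$ naturally.
\item Suppose that every $H^q(Y)$ is free of finite rank, with $H^0(Y)=\Z$ and $H^1(Y)=0$. Then $Y^\wedge$ is simply connected of finite type, and $H^q(Y)\cong H^q(Y^\wedge)$ for $q\geq 2$.
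\end{enumerate}
\end{lemma}

\begin{proof}
The functor $\Map(Y,-)$ preserves finite limits, and the homotopy groups of $\Map(Y,K(G,m))$ are the groups $H^{m-*}(Y;G)$. Every object of $\cT$ has a finite principal Postnikov tower, so (1) follows. On $\cT$ we have $\Map(Z,-)\simeq\colim_m\Map(\tau_{\leq m}Z,-)$. The Yoneda lemma gives $Z^\wedge\simeq\lim_m\tau_{\leq m}Z\simeq Z$, which is (2).

For (3) we build a Postnikov tower under $Y$. Given $Y\to A$ with $A\in\cT$, the relative cochain complex has finitely generated cohomology in each degree. It is therefore dual to a free chain complex of finite type, whose homology we denote by $H_*(A,Y)$. We construct $m$-truncated spaces $A_m\in\cT$ with $H_q(A_m,Y)=0$ for $q\leq m+1$. By hypothesis we can take $A_1$ to be a point.

Let $m\geq 2$ and $\pi=H_{m+1}(A_{m-1},Y)$. The identity of $\pi$ is a class in $H^{m+1}(A_{m-1},Y;\pi)$, that is, a map $A_{m-1}\to K(\pi,m+1)$ with a null-homotopy on $Y$. Let $A_m$ be its fibre, to which $Y$ lifts. Since $H_1(A_{m-1})=0$ and $H_{m+1}(K(\pi,m))=0$, the Serre spectral sequence shows that $H_q(A_{m-1},A_m)$ is $\pi$ for $q=m+1$ and vanishes for all other $q\leq m+2$. By construction $H_{m+1}(A_{m-1},Y)$ maps isomorphically to it. The exact sequence of the triple gives $H_q(A_m,Y)=0$ for $q\leq m+1$.

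The limit $Z=\lim_m A_m$ is simply connected of finite type. On $\cT$ we have
\[
\Map(Y,-)\simeq\colim_m\Map(A_m,-)\simeq\Map(Z,-),
\]
and we conclude by (2).
\end{proof}

\section{Construction of the coarse little discs operad}\label{s2}

\subsection{Well-separated subsets}
A \emph{gauge} is a continuous, strictly increasing function $\sigma\colon[0,\infty)\to[0,\infty)$ with $\sigma(t)\geq t$. It is \emph{fine} if $\sigma(0)=0$. We write $\fG$ for the directed poset of gauges and $\fF\subseteq\fG$ for that of fine gauges. Every non-decreasing function is bounded above by a gauge, which can be taken fine if the function tends to $0$ at $0$.

\begin{deff}
Two non-empty bounded subsets $U,V$ of a metric space $X$ are \emph{$\sigma$-separated} if
\[
\dist(U,V)>\sigma\big(\max(\diam U,\diam V)\big).
\]
We write $\sS_\sigma(X)$ for the operad of non-empty bounded subsets with this relation, and $\sO_\sigma(X)$ for the suboperad of open ones.
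\end{deff}

If $\sigma\leq\tau$, then $\sS_\tau(X)\subseteq\sS_\sigma(X)$. We obtain pro-operads $\sS_\fG(X)$ and $\sO_\fG(X)$ indexed by all gauges, and $\sO_\fF(X)$ indexed by the fine ones.

Given a second gauge $\lambda$, set
\[
U^\lambda=\{x\in X:\dist(x,U)<\lambda(\diam U)\},\qquad \sigma^\lambda(t)=\sigma\big(t+2\lambda(t)\big)+2\lambda(t).
\]
The gauge $\sigma^\lambda$ is fine if $\sigma$ and $\lambda$ are. Provided that $\lambda(\diam U)>0$, the set $U^\lambda$ is an open neighbourhood of $U$, and it increases with $U$. For such sets, the triangle inequality gives
\begin{equation}\label{thick}
U,V\text{ are $\sigma^\lambda$-separated}\quad\Longrightarrow\quad U^\lambda,V^\lambda\text{ are $\sigma$-separated}.
\end{equation}

\subsection{Coarse invariance}
A map $f\colon X\to X'$ is a \emph{coarse embedding} if there is a gauge $\kappa$ with
\[
d(fx,fy)\leq\kappa(d(x,y))\quad\text{and}\quad d(x,y)\leq\kappa(d(fx,fy))
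\]
for all $x,y$. Then $U\mapsto f(U)$ is a map $\sS_{\kappa\circ\sigma\circ\kappa}(X)\to\sS_\sigma(X')$ for every $\sigma$. Thus $\sS_\fG(X)$ is functorial in coarse embeddings. We call $f$ a \emph{coarse equivalence} if there is a coarse embedding $g$ such that $fg$ and $gf$ are at bounded distance from the identities. Quasi-isometries are examples.

\begin{lemma}\label{coarse}
For every tree $T$, the functor $\cR(-)_T$ takes the following maps to cohomology equivalences: the inclusion $\sO_\fG(X)\to\sS_\fG(X)$, and the map $\sS_\fG(X)\to\sS_\fG(X')$ induced by a coarse equivalence.
\end{lemma}

\begin{proof}
Take $\lambda(t)=t+1$. By \eqref{thick}, $U\mapsto U^\lambda$ is a map $\sS_{\sigma^\lambda}(X)\to\sO_\sigma(X)$. Since $U\subseteq U^\lambda$, its two composites with the inclusions induce maps homotopic to the transition maps. This proves the first claim.

If coarse embeddings $f,g$ are at distance at most $c$, take $\lambda(t)=t+c+1$. For every $\sigma$, the rule $U\mapsto f(U)^\lambda$ maps $\sS_\tau(X)$ to $\sS_\sigma(X')$ when $\tau$ is large, and $f(U)^\lambda$ contains both $f(U)$ and $g(U)$. So $f$ and $g$ induce the same map in cohomology, and the second claim follows.
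\end{proof}

\subsection{The definition}
\begin{deff}
For a non-empty metric space $X$, we define the dendroidal space $\cC(X)$ by
\[
\cC(X)_T=\big(\cR(\sS_\fG(X))_T\big)^\wedge .
\]
\end{deff}

It is functorial in coarse embeddings. By Lemmas \ref{completion} and \ref{coarse}, it takes coarse equivalences to equivalences.

\begin{construction}\label{defE}
Let $K$ be a connected aspherical space with finitely generated fundamental group $\Gamma$. Let $S\to K$ be a map from a non-empty finite set. Its homotopy fibre $S_b$ over a point $b$ is a free $\pi_1(K,b)$-set with finitely many orbits. Any two invariant metrics with finite balls on $S_b$ are coarsely equivalent through the identity, so they define the same pro-operad. We obtain a functor $b\mapsto\cC(S_b)$ on $K$. Set
\[
\Eco_{K,S}=\colim_{b\in K}\cC(S_b),\qquad \Eco_K=\colim_{S\to K}\Eco_{K,S},
\]
with colimits formed tree by tree. This involves no choices, so $\Eco_K$ is functorial in homotopy equivalences of $K$. In particular $\hAut(K)$ acts on it.

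A map $S\to S'$ over $K$ induces coarse equivalences $S_b\to S'_b$. The $\infty$-category of non-empty finite sets over $K$ has binary coproducts, so it is weakly contractible. Hence each map $\Eco_{K,S}\to\Eco_K$ is an equivalence. Taking $S$ to be a point gives $\Eco_K\simeq\cC(\Gamma)_{h\Gamma}$.
\end{construction}

\section{Clustered configurations}\label{s3}

In this section $n\geq 3$, and $K$ is one of the following:
\begin{itemize}
\item a closed aspherical $n$-manifold;
\item a finite aspherical simplicial complex whose fundamental group $\Gamma$ is a Poincar\'e duality group of dimension $n$. This means that $H^q(\Gamma;\Z\Gamma)$ is $\Z$ for $q=n$ and zero otherwise.
\end{itemize}
Choose a geodesic metric on $K$ (for manifolds, see \cite{Bi}) and lift it to the universal cover $X$. Then $X$ is a proper contractible metric space on which $\Gamma=\pi_1K$ acts cocompactly by isometries. In both cases $H^*_c(X)$ is a single copy of $\Z$ in degree $n$; for complexes, use $H^*_c(X)\cong H^*(\Gamma;\Z\Gamma)$ \cite[VIII.7]{Br}.

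The letter $\fJ$ stands for $\fG$ or, \emph{only when $K$ is a manifold}, for $\fF$. Everything below is proved for both choices.

\subsection{Uniform properties of the universal cover}
\begin{lemma}\label{uniform}\hfill
\begin{enumerate}
\item There is a fine gauge $\rho$ such that $B(x,r)\to B(x,\rho(r))$ is null-homotopic for all $x$ and all $r>0$.
\item For every $r$ there is $r'\geq r$ with the following properties for all $x$. The map
\[
H^*(X,X\setminus\overline B(x,r'))\to H^*_c(X)
\]
is onto, and every class in $H^*(X,X\setminus\overline B(x,r))$ which vanishes in $H^*_c(X)$ vanishes already in $H^*(X,X\setminus\overline B(x,r'))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\phi(r)$ be the infimum of the $s$ such that $B(x,r)$ is null-homotopic in $B(x,s)$ for all $x$. By cocompactness, $\phi$ is finite because $X$ is contractible, and it tends to $0$ at $0$ because $X$ is locally contractible. Choose a fine gauge with $\rho(r)\geq\phi(r)+r$.

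(2) For a complex, cocompactness lets us assume that all the balls $\overline B(x,r)$ lie in one finite subcomplex $C$. The group $H^*(X,X\setminus C)$ is finitely generated, as is $H^*_c(X)=\colim_{C'} H^*(X,X\setminus C')$. So both properties hold at some finite stage of this colimit.

For a manifold take $r'=\rho(r+1)$. The map from stage $r$ to stage $r'$ factors through
\[
H^*_c(B(x,r+1))\to H^*_c(B(x,r')).
\]
By Poincar\'e duality this is the map on homology induced by a null-homotopic inclusion, so it kills every class which vanishes in $X$. Surjectivity holds already for $H^n(X,X\setminus\{x\})$.
\end{proof}

We will twice take a directed colimit of Leray spectral sequences, possibly over shrinking bases, using the following remark. Suppose that a morphism of directed systems of sheaves has kernel and cokernel in which every term is killed by some transition map. Then it induces an isomorphism on the colimits of the cohomology groups. The vanishing of a transition map can be checked on stalks. All our spaces are open subsets of powers of $X$. They have bases of contractible open sets, and their sheaf and singular cohomology agree.

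Let $\Delta_r=\{(x,y):d(x,y)\leq r\}\subseteq X\times X$. For an open subset $Y\subseteq X^j$ and a coordinate map $\varphi\colon Y\to X$, let $\Theta_r\subseteq Y\times X$ be the preimage of $\Delta_r$.

\begin{lemma}\label{thom}
There are $c\geq 0$ and $u\in H^n(X\times X,(X\times X)\setminus\Delta_c)$ such that, for all $(Y,\varphi)$, multiplication by the pullback of $u$ is an isomorphism
\[
H^{*-n}(Y)\longrightarrow\colim_{r\geq c}H^*(Y\times X,(Y\times X)\setminus\Theta_r).
\]
If $K$ is a manifold, we may take $c=0$ and $u$ the Thom class of the diagonal. In that case the map to the term $r=0$ is also an isomorphism.
\end{lemma}

\begin{proof}
Let $\cH^q_r$ be the Leray sheaves of this pair over $Y$. Fix $b\in Y$ and put $x=\varphi(b)$. Over a small contractible neighbourhood $U$ of $b$, the set $\Theta_r$ lies between $U\times\overline B(x,r-1)$ and $U\times\overline B(x,r+1)$. This gives maps
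\[
H^q(X,X\setminus\overline B(x,r-1))\to(\cH^q_r)_b\to H^q(X,X\setminus\overline B(x,r+1))\to H^q_c(X),
\]
and a map from $\cH^q_r$ to the constant sheaf $H^q_c(X)$. By Lemma \ref{uniform}(2), this map is onto for large $r$, and its kernel is killed by a transition map.

So the colimit of the Leray spectral sequences has a single non-zero row, $E_2^{*,n}=H^*(Y;\Z)$. For $Y=X$, let $u$ represent the class $1$ in this row. The spectral sequence is natural in $Y$ and $H^*(Y)$-linear, which proves the first claim. For a manifold, the Thom class restricts to a generator of $H^n_c(X)$ on each fibre, and the last claim is the usual Thom isomorphism.
\end{proof}

We fix such a class $u$, taking the Thom class for manifolds. As $X\times X$ is contractible, $u=\delta\omega$ for a unique class $\omega\in H^{n-1}((X\times X)\setminus\Delta_c)$.

\subsection{From posets to configurations}
For a tree $T$ and a point $x\in X^{E(T)}$, write $x_{\leq e}=\{x_g:g\leq e\}$.

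\begin{deff}
The space of \emph{$T$-clustered configurations} is the open subset
\[
W_\sigma(T)=\{x\in X^{E(T)}: x_{\leq e}\text{ and }x_{\leq f}\text{ are $\sigma$-separated for all siblings }e,f\}.
\]
We write $W_\fJ(T)$ for the pro-space formed by these as $\sigma$ ranges over $\fJ$.
\end{deff}

For an operad $P$ of open subsets of $X$ and $F\in P^T$, put $\chi(F)=\prod_e F(e)\subseteq X^{E(T)}$. Define
\[
I(P)_T=\colim_{F\in P^T}\chi(F).
\]
This space maps to $\cR(P)_T$. For $P=\sO_\sigma(X)$ it also maps to $W_\sigma(T)$, because $x_{\leq e}\subseteq F(e)$ when $x\in\chi(F)$. Both maps are compatible with restriction along maps of trees which are injective on edges and take siblings to siblings.

\begin{prop}\label{span}
Both maps in
\[
\cR(\sO_\fJ(X))_T\longleftarrow I(\sO_\fJ(X))_T\longrightarrow W_\fJ(T)
\]
are cohomology equivalences.
\end{prop}

\begin{proof}
Write $A_\sigma=\sO_\sigma(X)^T$. For $x\in W_\sigma(T)$, consider the poset of those $F\in A_\sigma$ with $x\in\chi(F)$. It is closed under intersections. It is non-empty, because the $\varepsilon$-neighbourhoods of the sets $x_{\leq e}$ belong to it for small $\varepsilon$. So it is weakly contractible, and the right-hand map is an equivalence for each $\sigma$ by Theorem \ref{cited}(3).

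The relative cohomology of the left-hand map is computed, up to a shift, by a first quadrant spectral sequence with $E_2^{a,b}=H^a(A_\sigma;\widetilde H^b(\chi))$. Take $\lambda(t)=\rho(2t)$. A non-empty bounded open set $U$ has positive diameter and is contained in $B(x,2\diam U)$ for any $x\in U$. Hence $U\to U^\lambda$ is null-homotopic.

By \eqref{thick}, $F\mapsto F^\lambda$ is a map $\vartheta\colon A_{\sigma^\lambda}\to A_\sigma$, and the inclusion $\iota$ satisfies $\iota\leq\vartheta$. The transition map on $E_2$ therefore factors as
\[
H^a(A_\sigma;\widetilde H^b(\chi))\to H^a(A_{\sigma^\lambda};\widetilde H^b(\chi\circ\vartheta))\to H^a(A_{\sigma^\lambda};\widetilde H^b(\chi)).
\]
The second map is zero, since every $\chi(F)\to\chi(F^\lambda)$ is null-homotopic. So the colimit over $\fJ$ of the spectral sequences vanishes.
\end{proof}

\subsection{The cohomology of clustered configurations}
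For siblings $f,e$ and $\sigma(0)\geq c$, pulling back $\omega$ along $x\mapsto(x_f,x_e)$ gives a class $\omega_{fe}\in H^{n-1}(W_\sigma(T))$.

List the edges as $e_0,\dots,e_m$, in such a way that their distance from the root does not decrease. An \emph{admissible monomial} is a product $\prod_{e\in A}\omega_{f(e)e}$, where $A$ is a set of edges and each $f(e)$ is a sibling of $e$ listed before $e$. The following is the main computation of the paper.

\begin{prop}\label{basis}
The group $H^*(W_\fJ(T))$ is free abelian, and the admissible monomials form a basis.
\end{prop}

\begin{proof}
Define $W^j_\sigma\subseteq X^{j+1}$ in the same way as $W_\sigma(T)$, using only the edges $e_0,\dots,e_j$. The space $W^0_\sigma=X$ is contractible. Fix $j\geq 1$ and write $W_\sigma=W_\sigma^{j-1}$ and $e=e_j$. Let $a$ be the edge immediately below $e$, and let $f_1,\dots,f_k$ be the siblings of $e$ listed before it. By induction, it suffices to show that $H^*(W^j_\fJ)$ is a free $H^*(W_\fJ)$-module on $1,\omega_{f_1e},\dots,\omega_{f_ke}$.

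No edge above an $f_i$ is listed before $e$. So for $x\in W_\sigma$ and $y\in X$, the point $(x,y)$ lies in $W^j_\sigma$ exactly when the following hold:
\begin{enumerate}
\item[(a)] $d(x_{f_i},y)>\sigma(0)$ for all $i$;
\item[(b)] $x_{\leq g}\cup\{y\}$ and $x_{\leq h}$ are $\sigma$-separated for all pairs of siblings $(g,h)$ with $a\leq g$.
\end{enumerate}
Let $L_\sigma\subseteq W_\sigma\times X$ be the open subset defined by (b) alone. Write $\pi_\sigma\colon L_\sigma\to W_\sigma$ for the projection and $L_\sigma(x)$ for its fibre. If there are no pairs $(g,h)$ as in (b), then $L_\sigma=W_\sigma\times X$. In that case Step 2 below is immediate and Step 1 is not needed.

\medskip
\noindent\emph{Step 1: the fibres of $L_\sigma$ are interleaved with balls.} Let $\sigma,\lambda\in\fJ$ and $\tau=\sigma^\lambda$. For $x\in W_\tau$ and $(g,h)$ as in (b), put
\[
t_{gh}=\tau^{-1}\big(\dist(x_{\leq g},x_{\leq h})\big),\qquad s(x)=\min_{(g,h)}t_{gh}.
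\]
The function $s$ is positive and continuous, and both $x_{\leq g}$ and $x_{\leq h}$ have diameter less than $t_{gh}$. We claim that
\begin{equation}\label{balls}
x_{f_i}\in B(x_a,s(x)),\qquad L_\tau(x)\subseteq B(x_a,s(x)),\qquad B\big(x_a,\lambda(s(x))\big)\subseteq L_\sigma(x).
\end{equation}
The first statement holds because $x_a$ and $x_{f_i}$ belong to every $x_{\leq g}$. If $y\in L_\tau(x)$, then
\[
\tau(d(x_a,y))<\dist(x_{\leq g}\cup\{y\},x_{\leq h})\leq\tau(t_{gh}),
\]
which gives the second. For the third, let $d(x_a,y)<\lambda(s(x))$ and write $t=t_{gh}\geq s(x)$. Then $x_{\leq g}\cup\{y\}$ and $x_{\leq h}$ have diameters less than $t+\lambda(t)$. Their distance is at least $\tau(t)-\lambda(t)\geq\sigma(t+\lambda(t))$. So they are $\sigma$-separated.

\medskip
\noindent\emph{Step 2: the map $L_\fJ\to W_\fJ$ is a cohomology equivalence.} Apply Step 1 with $\lambda(t)=2\rho(2t)$. Fix $x\in W_\tau$, and put $B=B(x_a,2s(x))$ and $B'=B(x_a,\rho(2s(x)))$. By \eqref{balls} and the continuity of $s$, every small contractible neighbourhood $U$ of $x$ in $W_\tau$ satisfies
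\[
\pi_\tau^{-1}(U)\subseteq U\times B\subseteq U\times B'\subseteq\pi_\sigma^{-1}(U).
\]
In particular $\pi_\sigma^{-1}(U)$ is non-empty. As $B\to B'$ is null-homotopic, so is $\pi_\tau^{-1}(U)\to\pi_\sigma^{-1}(U)$.

Hence the transition from $\sigma$ to $\tau$ kills the kernel and the cokernel of $\Z\to R^0\pi_{\sigma*}\Z$, as well as $R^q\pi_{\sigma*}\Z$ for $q>0$. The colimit of the Leray spectral sequences gives $H^*(W_\fJ)\cong H^*(L_\fJ)$.

\medskip
\noindent\emph{Step 3: removing the siblings.} Let $\Theta^i_r$ be the set of $(x,y)$ with $d(x_{f_i},y)\leq r$, and let $\Theta_r=\bigcup_i\Theta^i_r$. Then $W^j_\sigma=L_\sigma\setminus\Theta_{\sigma(0)}$. Let $r$ range over $[c,\infty)$ if $\fJ=\fG$, and let $r=0$ if $\fJ=\fF$. In both cases the pairs $(\sigma,\sigma(0))$ are cofinal among the pairs $(\sigma,r)$, so
\[
H^*(L_\fJ,W^j_\fJ)=\colim_r\colim_\sigma H^*(L_\sigma,L_\sigma\setminus\Theta_r).
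\]

Fix $r$ and apply Step 1 with $\lambda(t)=t+r$. By \eqref{balls}, the part of $\Theta_r$ over $W_\tau$ is contained in $L_\sigma$. So the middle map in the following chain of restrictions is an excision isomorphism, where all groups are taken relative to the complement of $\Theta_r$:
\[
H^*_{\Theta_r}(L_\sigma)\longrightarrow H^*_{\Theta_r}(L_\sigma|_{W_\tau})\xleftarrow{\ \cong\ }H^*_{\Theta_r}(W_\tau\times X)\longrightarrow H^*_{\Theta_r}(L_\tau).
\]
It follows that $H^*_{\Theta_r}(W_\sigma\times X)\to H^*_{\Theta_r}(L_\sigma)$ becomes an isomorphism in the colimit over $\sigma$.

Once $\sigma(0)\geq 2r$, the closed sets $\Theta^i_r$ are pairwise disjoint over $W_\sigma$, and $H^*_{\Theta_r}(W_\sigma\times X)$ is the direct sum of the groups $H^*_{\Theta^i_r}(W_\sigma\times X)$. Now exchange the two colimits and apply Lemma \ref{thom}. We find that $H^*(L_\fJ,W^j_\fJ)$ is a free $H^*(W_\fJ)$-module on the classes $\delta\omega_{f_1e},\dots,\delta\omega_{f_ke}$.

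In particular the connecting map $\delta$ of the pair is onto, and we have a short exact sequence
\[
0\longrightarrow H^*(L_\fJ)\longrightarrow H^*(W^j_\fJ)\xrightarrow{\ \delta\ }H^{*+1}(L_\fJ,W^j_\fJ)\longrightarrow 0.
\]
Together with Step 2, this gives the required basis.
\end{proof}

\section{The operad of a Poincar\'e duality group}\label{s4}

Recall from \cite{Co} that $H^*(\E_n(k))=H^*(\Conf_k(\mathbb{R}^n))$ is generated by classes $\omega_{ij}$ of degree $n-1$, subject to the relations
\begin{equation}\label{arnold}
\omega_{ji}=(-1)^n\omega_{ij},\qquad\omega_{ij}^2=0,\qquad\omega_{il}\,\omega_{jl}=\omega_{ij}\,\omega_{jl}-\omega_{ij}\,\omega_{il}.
\end{equation}
The admissible monomials form a basis of it.

\begin{theorem}\label{duality}
Let $K$ be a finite aspherical complex or a closed aspherical manifold whose fundamental group $\Gamma$ is a Poincar\'e duality group of dimension $n\geq 3$.
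\begin{enumerate}
\item The dendroidal space $\cC(\Gamma)$ is a reduced $\infty$-operad, and it depends only on the quasi-isometry class of $\Gamma$.
\item Its spaces of operations $\cC(\Gamma)(k)$ are simply connected of finite type. There are ring isomorphisms $H^*(\cC(\Gamma)(k))\cong H^*(\E_n(k))$, compatible with permutations and operadic composition.
\item The dendroidal space $\Eco_K$ is an $\infty$-operad with space of colours $K$. The action of $\hAut(K)$ on it lifts the tautological action on $K$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $K$ is as in Section \ref{s3}. The inclusion of an orbit is a coarse equivalence $\Gamma\to X$. By Lemma \ref{coarse} and Propositions \ref{span} and \ref{basis}, the cohomology of $\cR(\sS_\fG(\Gamma))_T$ is free on the admissible monomials. As $n\geq 3$, Lemma \ref{completion}(3) shows that $\cC(\Gamma)_T$ is simply connected of finite type, with the same cohomology. In particular it is contractible for $T=\eta,C_0,C_1$, and $\cC(\Gamma)(2)\simeq S^{n-1}$.

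Each class $\omega_{fe}$ is pulled back from the corolla of the vertex with inputs $f$ and $e$. By the K\"unneth formula, the map $\cC(\Gamma)_T\to\prod_v\cC(\Gamma)_{C_v}$ takes a basis of cohomology to a basis. It is therefore an equivalence. Together with Lemma \ref{coarse}, this proves (1). Statement (3) follows from Lemma \ref{assembly} and Construction \ref{defE}.

It remains to identify the structure on cohomology. Write $O=\cC(\Gamma)$. Inserting the nullary operation in all inputs except $i$ and $j$ gives a map $O(k)\to O(2)$. On posets, this map forgets the other inputs. So $\omega_{ij}$ is the pullback along it of the generator $\omega$ of $H^{n-1}(O(2))$. Hence $\omega_{ij}^2=0$, and $\omega_{ji}=\epsilon\,\omega_{ij}$ for a fixed sign $\epsilon$.

This description also determines the pullback of $\omega_{ij}$ along a partial composition, as it does for $\E_n$. If both $i$ and $j$ are inputs of the inner operation, the pullback is the corresponding class of the inner factor. Otherwise it is the corresponding class of the outer factor.

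In $H^*(O(3))$ we can write $\omega_{13}\omega_{23}=a\,\omega_{12}\omega_{13}+b\,\omega_{12}\omega_{23}$ with $a,b\in\Z$. Pull this back along the three compositions $O(2)\times O(2)\to O(3)$, and let $\alpha$ and $\beta$ be the inner and outer generators.
\begin{itemize}
\item With inner inputs $\{1,2\}$ we get $0=(a+b)\alpha\beta$.
\item With inner inputs $\{2,3\}$ we get $\beta\alpha=b\,\beta\alpha$.
\item With inner inputs $\{1,3\}$ we get $\epsilon\,\alpha\beta=a\,\beta\alpha$.
\end{itemize}
Thus $b=1$, $a=-1$ and $\epsilon=(-1)^n$. So the relations \eqref{arnold} hold in arity three, and by pullback in every arity. The resulting ring maps $H^*(\E_n(k))\to H^*(O(k))$ take a basis to a basis, and they respect permutations and composition.
\end{proof}

\section{The equivalence with the little discs operad}\label{s5}

Let $M$ be a closed aspherical manifold of dimension $n\geq 3$, with fundamental group $\Gamma$ and universal covering $p\colon X\to M$. We metrize $X$ as in Section \ref{s3}.

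\subsection{Discs in the universal cover}
Let $\sD$ be the operad of those discs in $X$ on which $p$ is injective, with the relation of disjointness. For a fine gauge $\sigma$, let $\sD_\sigma$ be the operad of the bounded ones, with the relation of $\sigma$-separation. It is contained in both $\sD$ and $\sO_\sigma(X)$. Put
\[
Q(T)=\{x\in X^{E(T)}:x_e\neq x_f\text{ for all siblings }e,f\}\cong X\times\prod_v\Conf_{k_v}(X),
\]
where $k_v$ is the number of inputs of $v$. For every operad $P$ of open subsets of $X$, there is a map $I(P)_T\to Q(T)$, natural for inclusions of operads.

\begin{lemma}\label{discs}\hfill
\begin{enumerate}
\item The space $Q(T)$ is simply connected of finite type, and $W_\fJ(T)\to Q(T)$ is a cohomology equivalence for $\fJ=\fF$ and for $\fJ=\fG$.
\item For $P=\sD$ and for $P=\sD_\sigma$, both maps $\cR(P)_T\leftarrow I(P)_T\to Q(T)$ are equivalences.
\end{enumerate}
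\end{lemma}

\begin{proof}
Let $U\subseteq X$ be a disc and $A\subseteq U$ a finite set. The inclusion $U\setminus A\to X\setminus A$ is a homology isomorphism by excision, and both spaces are simply connected since $n\geq 3$. By induction on $k$, using the fibrations of \cite{FN}, the map $\Conf_k(U)\to\Conf_k(X)$ is an equivalence. It is compatible with the classes $\omega_{ij}$. Therefore $Q(T)$ is simply connected of finite type, and its cohomology is free on the admissible monomials. Now (1) follows from Proposition \ref{basis}.

In (2), the left-hand map is an equivalence because each $\chi(F)$ is contractible. For the right-hand map we argue by induction on the number of vertices. The colours containing a given point form a cofiltered poset, so the case $T=\eta$ follows from Theorem \ref{cited}(3).

Otherwise, choose a vertex whose $k\geq 0$ inputs are all leaves, and let $e$ be its output. Let $T'$ be the tree obtained by removing this vertex and its inputs. For a colour $U$, let $A_k(U)$ be the poset of tuples $(U_1,\dots,U_k)$ which admit an operation to $U$. Then $P^T$ is the Grothendieck construction of the covariant functor $F'\mapsto A_k(F'(e))$ on $P^{T'}$.

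Small enough discs around distinct points are disjoint, and they are $\sigma$-separated because $\sigma$ is fine. So the tuples containing a given configuration form a cofiltered poset. Theorem \ref{cited}(3) gives
\[
\colim_{A_k(U)}U_1\times\dots\times U_k\simeq\Conf_k(U)\simeq\Conf_k(X),
\]
naturally in $U$. Hence $I(P)_T\simeq I(P)_{T'}\times\Conf_k(X)$, compatibly with the maps to $Q(T)=Q(T')\times\Conf_k(X)$.
\end{proof}

\subsection{The comparison}
\begin{theorem}\label{main}
There is an equivalence of $\infty$-operads $\E_M\simeq\Eco_M$ which induces the identity of $M$ on spaces of colours. It is equivariant for the discrete group of homeomorphisms of $M$, acting on $\E_M$ through $\Disk(M)$ and on $\Eco_M$ through $\hAut(M)$.
\end{theorem}

\begin{proof}
Let $S\subseteq M$ be a non-empty finite set. Consider the following zigzag of pro-operads with $\Gamma$-action, in which all maps are inclusions on colours:
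\begin{equation}\label{zigzag}
\sD\longleftarrow\{\sD_\sigma\}_{\sigma\in\fF}\longrightarrow\sO_\fF(X)\longleftarrow\sO_\fG(X)\longrightarrow\sS_\fG(X)\longleftarrow\sS_\fG(p^{-1}S).
\end{equation}
The third map comes from the inclusion $\fF\subseteq\fG$.

We claim that $\cR(-)_T$ takes each of these maps to a cohomology equivalence. For the last two this is Lemma \ref{coarse}. If $P$ is any of the first four terms, then both maps
\[
\cR(P)_T\longleftarrow I(P)_T\longrightarrow Q(T)
\]
are cohomology equivalences, by Proposition \ref{span} and Lemma \ref{discs}. These maps are natural in $P$, which proves the claim for the first three.

Now apply the completion. The space $\cR(\sD)_T\simeq Q(T)$ is simply connected of finite type, so it is its own completion. We obtain a $\Gamma$-equivariant equivalence of dendroidal spaces
\begin{equation}\label{upstairs}
\cR(\sD)\simeq\cC(p^{-1}S).
\end{equation}

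A chain $F_0\leq\dots\leq F_m$ in $\Disk(M)^T$ lifts uniquely to $\sD^T$ once we choose a lift of the disc which $F_m$ assigns to the root. So $\Gamma$ acts freely on the nerve of $\sD^T$, with quotient the nerve of $\Disk(M)^T$. Taking homotopy orbits in \eqref{upstairs} gives
\[
\cR(\Disk(M))\simeq\cR(\sD)_{h\Gamma}\simeq\cC(p^{-1}S)_{h\Gamma}=\Eco_{M,S}\simeq\Eco_M.
\]
The right-hand side is a complete dendroidal Segal space by Theorem \ref{duality}. By Theorem \ref{cited}(1) and (2), the left-hand side is therefore $\E_M$. All the equivalences lie over $B\Gamma\simeq M$, which proves the statement about colours.

Finally, let $H$ be the group of homeomorphisms of $M$, and let $\widetilde H$ be the group of their lifts to $X$, an extension of $H$ by $\Gamma$. By cocompactness, each element of $\widetilde H$ is a coarse embedding with a fine gauge $\kappa$. So $\widetilde H$ acts on the first five terms of \eqref{zigzag}, and on the diagram formed by the last term as $S$ varies. The maps are equivariant. Taking homotopy $\Gamma$-orbits and the colimit over the directed poset of subsets $S$, we get $H$-equivariant equivalences
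\[
\cR(\Disk(M))\simeq\cC(X)_{h\Gamma}\xleftarrow{\ \simeq\ }\colim_{S\subseteq M}\Eco_{M,S}\xrightarrow{\ \simeq\ }\Eco_M .\qedhere
\]
\end{proof}

\subsection{Homotopy invariance}
\begin{coro}\label{invariance}
Let $f\colon M\to N$ be a homotopy equivalence of closed aspherical manifolds, of any dimension $n$.
\begin{enumerate}
\item There is an equivalence $\E_M\simeq\E_N$ which induces $f$ on spaces of colours.
\item The maps $\theta_M$ and $\theta_N\circ f$ from $M$ to $B\Aut(\E_n)$ are homotopic.
\item For every symmetric monoidal $\infty$-category $\mathcal V$, the $\infty$-categories of locally constant $\Disk(M)$-algebras and of locally constant $\Disk(N)$-algebras in $\mathcal V$ are equivalent, naturally in $\mathcal V$.
\end{enumerate}
\end{coro}

\begin{proof}
If $n\leq 2$, then $f$ is homotopic to a homeomorphism. If $n\geq 3$, Theorem \ref{main} and Construction \ref{defE} give $\E_M\simeq\Eco_M\simeq\Eco_N\simeq\E_N$. This proves (1). The map $\theta_M$ is recovered from $\E_M$ by sending a colour to the reduced operad of operations at that colour \cite{KK2}, which gives (2). Statement (3) follows from (1) and Theorem \ref{cited}(2).
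\end{proof}

When $\mathcal V$ is the $\infty$-category of spaces, the rectification theorem of \cite{Pr} translates (3) into a statement about dendroidal left fibrations. It identifies those over the nerve of $\Disk(M)$ with those over the nerve of $\Disk(N)$, where on both sides inclusions of discs are required to induce equivalences of fibres.

\begin{coro}\label{action}
If $M$ is a closed aspherical manifold of dimension at least three, the map of $\infty$-groups $\Aut(\E_M)\to\hAut(M)$ has a section. Its restriction to the discrete group of homeomorphisms is the natural action.
\end{coro}

\begin{proof}
Transport the action of Theorem \ref{duality}(3) along the equivalence of Theorem \ref{main}.
\end{proof}

\begin{rmk}
These statements reach cases where their geometric counterparts fail. Corollary \ref{invariance} applies to the non-homeomorphic four-manifolds of \cite{OA1}, and Theorem \ref{duality} applies to the group of \cite{OA2}, for which there is no closed aspherical manifold. Corollary \ref{action} applies to the manifolds of Block and Weinberger \cite{BW}, which have finite groups of outer automorphisms that cannot be realized by groups of homeomorphisms.
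\end{rmk}

\begin{rmk}
We do not claim that $f$ preserves Pontryagin classes, so Corollary \ref{invariance} does not settle the Novikov conjecture. Nor do we claim that the equivalence $\E_M\simeq\E_N$ preserves factorization homology over the whole manifold. That would involve the configuration spaces of $M$. Their covers are obtained from powers of $X$ by removing all the translates of the diagonals, whereas our argument removes only the diagonals themselves.
\end{rmk}

\begin{rmk}
By Theorem \ref{main} and coarse invariance, $\cC(\Gamma)\simeq\E_n$ whenever $\Gamma$ is quasi-isometric to the fundamental group of a closed aspherical $n$-manifold, with $n\geq 3$. For a general Poincar\'e duality group, Theorem \ref{duality} identifies only the cohomology of $\cC(\Gamma)$. We leave open whether it is always equivalent to $\E_n$.
\end{rmk}

\begin{thebibliography}{KaKl}

\bibitem[ACP]{ACP} K.~Arakawa, V.~Carmona and F.~Pratali, \emph{Relative dendroidal Rezk nerve and applications}, arXiv:2606.11895.

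\bibitem[AM]{AM} M.~Artin and B.~Mazur, \emph{Etale homotopy}, Lecture Notes in Math. 100, Springer, 1969.

\bibitem[Bi]{Bi} R.~H.~Bing, \emph{Partitioning a set}, Bull. Amer. Math. Soc. 55 (1949), 1101--1110.

\bibitem[BK]{BK} A.~K.~Bousfield and D.~M.~Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem[Br]{Br} K.~S.~Brown, \emph{Cohomology of groups}, Graduate Texts in Math. 87, Springer, 1982.

\bibitem[BW]{BW} J.~Block and S.~Weinberger, \emph{On the generalized Nielsen realization problem}, Comment. Math. Helv. 83 (2008), 21--33.

\bibitem[CC]{CC} D.~Calaque and V.~Carmona, \emph{Algebras over not too little discs}, arXiv:2407.18192.

\bibitem[CK]{CK} P.~B.~Callahan and S.~R.~Kosaraju, \emph{A decomposition of multidimensional point sets with applications to $k$-nearest-neighbors and $n$-body potential fields}, J. ACM 42 (1995), 67--90.

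\bibitem[Co]{Co} F.~R.~Cohen, \emph{The homology of $\mathcal C_{n+1}$-spaces, $n\geq 0$}, in: The homology of iterated loop spaces, Lecture Notes in Math. 533, Springer, 1976.

\bibitem[Da]{Da} M.~W.~Davis, \emph{Groups generated by reflections and aspherical manifolds not covered by Euclidean space}, Ann. of Math. 117 (1983), 293--324.

\bibitem[FN]{FN} E.~Fadell and L.~Neuwirth, \emph{Configuration spaces}, Math. Scand. 10 (1962), 111--118.

\bibitem[FW]{FW} S.~Ferry and S.~Weinberger, \emph{Curvature, tangentiality, and controlled topology}, Invent. Math. 105 (1991), 401--414.

\bibitem[HA]{HA} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[HM]{HM} V.~Hinich and I.~Moerdijk, \emph{On the equivalence of Lurie's $\infty$-operads and dendroidal $\infty$-operads}, J. Topol. 17 (2024).

\bibitem[KaKl]{KaKl} M.~Kapovich and B.~Kleiner, \emph{Coarse Alexander duality and duality groups}, J. Differential Geom. 69 (2005), 279--352.

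\bibitem[KK1]{KK1} M.~Krannich and A.~Kupers, \emph{The Disc-structure space}, arXiv:2205.01755.

\bibitem[KK2]{KK2} M.~Krannich and A.~Kupers, \emph{$\infty$-operadic foundations for embedding calculus}, arXiv:2409.10991.

\bibitem[Ku]{Ku} A.~Kupers, \emph{Manifolds and Disc-presheaves}, arXiv:2509.26392.

\bibitem[L\"u]{Lue} W.~L\"uck, \emph{Survey on aspherical manifolds}, arXiv:0902.2480.

\bibitem[OA1]{OA1} OpenAI, \emph{Nonhomeomorphic closed aspherical four-manifolds with the same homotopy type}, preprint, October 2026, github.com/openai/math.

\bibitem[OA2]{OA2} OpenAI, \emph{A PD$_4$ group without an aspherical manifold model}, preprint, September 2026, github.com/openai/math.

\bibitem[Pr]{Pr} F.~Pratali, \emph{Rectification of dendroidal left fibrations}, arXiv preprint, February 2025.

\end{thebibliography}

\end{document}
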